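\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title[Uniqueness of cylindrical tangent cones]{On uniqueness of cylindrical tangent cones for Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness for a class of Ricci-flat tangent cones with singular cross-section in every dimension $n\geq 5$. If one tangent cone is $\RR\times C(N)$, where $N$ is a smooth Einstein manifold satisfying an explicit spectral condition, then it is the only one. This holds at infinity on Ricci-flat manifolds with Euclidean volume growth, and at every point of a noncollapsed limit of manifolds with bounded Ricci curvature. Nothing is assumed about the geometry near the singular line. The proof rests on a sharp volume comparison for Einstein spaces near a spherical suspension.
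\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $M^n$ be a complete Ricci-flat manifold with Euclidean volume growth. By \cite{ChC1}, every Gromov-Hausdorff limit of rescalings $(M,r_i^{-2}g)$ with $r_i\to\infty$ is a metric cone. Colding and Minicozzi \cite{CM} proved that this tangent cone does not depend on the sequence as soon as one tangent cone has a smooth cross-section. They proved the same for local tangent cones of noncollapsed Einstein limits.

The problem left open is uniqueness when the cross-section is singular. The first case is a cylinder $\RR\times C(N)$, which is singular along a line. Here $(N,g_0)$ is a closed connected manifold of dimension $m=n-2\geq 3$ with $\Ric=(m-1)\,g_0$. We always exclude the unit sphere, for which the cylinder is $\RR^n$.

Our hypothesis on $N$ concerns the Lichnerowicz operator
\begin{equation}
(\cL h)_{ij}=(\Delta h)_{ij}+2\,R_{ikj\ell}\,h_{k\ell}\,.
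\end{equation}
Call $\mu$ an \emph{eigenvalue of $N$} if $\cL h=-\mu\,h$ for some nonzero trace-free, divergence-free symmetric $2$-tensor $h$. We say that $N$ is \emph{rigid} if $0$ is not an eigenvalue. We say that $N$ is \emph{admissible} if every eigenvalue satisfies:
\begin{enumerate}
\item[(A1)] $\mu\geq-\frac14\,(m+1)(m-3)$.
\item[(A2)] $\mu\neq-j\,(m-1-j)$ for each integer $j$ with $1\leq j\leq\frac{m-3}{2}$.
\end{enumerate}
Only the finitely many negative eigenvalues are restricted by (A1) and (A2).

\begin{Thm}[Uniqueness at $\infty$]\label{t:main}
Let $N$ be rigid and admissible. If a complete Ricci-flat manifold with Euclidean volume growth has $\RR\times C(N)$ as a tangent cone at infinity, then it has no other.
\end{Thm}

The local statement needs only a two-sided bound on the Ricci curvature:

\begin{Thm}[Local uniqueness]\label{t:local}
Let $N$ be rigid and admissible. Let $X$ be a Gromov-Hausdorff limit of complete pointed $n$-manifolds $(M_i,x_i)$ with uniformly bounded Ricci curvature and $\inf_i\Vol(B_1(x_i))>0$. If $\RR\times C(N)$ is a tangent cone at $x\in X$, then it is the only tangent cone at $x$.
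\end{Thm}

The following manifolds are rigid and admissible; see Appendix \ref{s:ex}.
\begin{itemize}
\item Every strictly stable Einstein manifold, and in particular every spherical space form.
\item The products $\Sp^p\times\Sp^q$ with $p,q\geq2$ and $p+q\geq11$.
\item Every $N$ with nonnegative sectional curvature and $m\geq11$, unless one of the three numbers $0$, $-(m-2)$, $-2(m-3)$ is an eigenvalue.
\end{itemize}
The cones over $\Sp^p\times\Sp^q$ are the tangent cones at infinity of B\"ohm's complete Ricci-flat metrics \cite{Bo2}. Thus these cylinders do occur, and their singular line can be smoothed out.

\vskip2mm
Uniqueness for Ricci-flat cones goes back to Cheeger and Tian \cite{ChT}, who assumed smooth and integrable cross-sections. It can fail if the Ricci curvature is only bounded below, \cite{ChC2}, \cite{CN2}, and it can fail for collapsed Ricci-flat metrics, \cite{Ha}. For singular cross-sections, Donaldson and Sun \cite{DS} proved uniqueness on limits of polarized K\"ahler-Einstein manifolds by algebraic methods. Cheeger, Jiang and Naber \cite{CJN} proved it outside a set of $(n-4)$-dimensional measure zero under a two-sided Ricci bound.

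The closest earlier work is that of Huang and Ozuch \cite{HO}, who proved Theorems \ref{t:main} and \ref{t:local} for $n=5$. In that dimension $N$ is a space form and the cone is flat. By analyzing the bubble trees of degenerating Einstein $4$-orbifolds, they showed that its cross-section is isolated among Einstein $4$-orbifolds. No such description of bubbles is available in higher dimensions. Moreover, as they point out, isolation is false there in general, since the Einstein metrics of \cite{Bo1} converge to spherical suspensions. To our knowledge, the theorems above are the first for non-flat Ricci-flat cones with singular cross-section outside the K\"ahler setting.

The corresponding problem for minimal submanifolds was studied by Simon \cite{S}, whose hypotheses also exclude resonances of the kind in (A2). Sz\'ekelyhidi \cite{Sz} later treated a resonant case.

\subsection{Proving uniqueness}
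The cross-section of $\RR\times C(N)$ is the spherical suspension $S(N)$. This is the completion of
\begin{equation}
\left(-\tfrac{\pi}{2},\tfrac{\pi}{2}\right)\times N\,,\qquad \bar g=dt^2+\cos^2t\;g_0\,.
\end{equation}
As in \cite{HO}, we deduce uniqueness from an isolation statement. However, all tangent cones at a given point have the same volume, so it is enough to isolate $S(N)$ among cross-sections of that volume.

In the next theorem, an \emph{Einstein space} is a possibly singular $(m+1)$-dimensional space with $\Ric=m\,g$, in the sense of Subsection \ref{ss:spaces}. Closed Einstein manifolds and cross-sections of tangent cones are examples. Integrability is recalled in Section \ref{s:equator}; rigid manifolds are integrable.

\begin{Thm}[Volume comparison]\label{t:vol}
Let $N$ be admissible and integrable. Every Einstein space $Y$ that is sufficiently Gromov-Hausdorff close to $S(N)$ satisfies
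\begin{equation}
\Vol(Y)\leq\Vol(S(N))\,.
\end{equation}
If equality holds, then $Y$ is the suspension of a smooth Einstein manifold diffeomorphic to $N$. If in addition $N$ is rigid, then $Y$ is isometric to $S(N)$.
\end{Thm}

To prove this, we perturb the equator of $S(N)$ to a minimal hypersurface $\Sigma\subset Y$. Let $B$ be the trace-free second fundamental form of the hypersurfaces parallel to $\Sigma$, and let $\delta$ be its size near $\Sigma$. Set $I=\int_{-\pi/2}^{\pi/2}\cos^mt\,dt$, so that $\Vol(S(N))=I\,\Vol(N)$. Keeping the term that is usually dropped in the Heintze-Karcher inequality \cite{HK} gives
\begin{equation}\label{e:sketch}
\Vol(Y)\leq I\,\Vol(\Sigma)-c\int\cos^2t\,|B|^2\,.
\end{equation}
Since $N$ is critical for the Einstein-Hilbert functional, $\Vol(\Sigma)$ differs from $\Vol(N)$ only by $O(\delta^2)$. Hence, if $Y$ has at least the volume of $S(N)$, then the integral in \eqref{e:sketch} is $O(\delta^2)$ however close to the poles it is taken. Dividing by $\delta$ and passing to a limit gives a nonzero $L^2$ solution of a linear equation on $S(N)$. Admissibility rules this out.

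\subsection{Effective uniqueness}
Let $v$ be the vertex of $\RR\times C(N)$. Given a point $x$, define
\begin{equation}
\Theta_r=r^{-1}\,d_{GH}\big(B_r(x),B_r(v)\big)\,,
\end{equation}
where $d_{GH}$ is the pointed Gromov-Hausdorff distance between the closed balls. Theorems \ref{t:main} and \ref{t:local} both follow from:

\begin{Thm}[Effective uniqueness]\label{t:eff}
Let $N$ be rigid and admissible. For each $\epsilon>0$ there is $\sigma>0$ with the following property. Let $0<r_1<r_2$, and let $x$ lie in a complete $n$-manifold with $|\Ric|\leq\sigma\,r_2^{-2}$, or in a noncollapsed limit of such manifolds. Suppose that
\begin{equation}\label{e:pinch}
\left|\frac{\Vol(B_r(x))}{\Vol(B_r(v))}-1\right|\leq\sigma\quad\text{for all }r\in[\sigma\,r_1,\,r_2/\sigma]\,.
\end{equation}
If $\Theta_r\leq\sigma$ for one $r\in[r_1,r_2]$, then $\Theta_r\leq\epsilon$ for all $r\in[r_1,r_2]$.
\end{Thm}

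The constant $\sigma$ is independent of $r_1$ and $r_2$.

\subsection{Key difficulties and what remains open}
The main difficulty is that $Y$ is not smoothly close to $S(N)$ near the poles. Its topology there is unknown, and it may have further singularities. The deviation of $Y$ from $S(N)$ could concentrate in this region and then be invisible to a linearized equation. The strategy of combining an $L^2$ bound near the singular set with a classification of Jacobi fields is Simon's \cite{S}. Here the $L^2$ bound comes from \eqref{e:sketch}, in which the unknown region can only lower the volume. The same sign appears in the theorem of Biquard and Hein \cite{BH} on the renormalized volume of Ricci-flat ALE $4$-manifolds.

The two conditions have the following meaning. An eigenvalue $\mu=-\gamma\,(m-1-\gamma)$ with $\gamma\leq\frac{m-1}{2}$ gives infinitesimal Ricci-flat deformations of $C(N)$ of sizes $r^{-\gamma}$ and $r^{\gamma+1-m}$. Condition (A1) says that the second is not square integrable at the vertex. Condition (A2) says that the first does not decay at an integer rate.

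These results fall short of settling uniqueness for all singular cones. We do not treat cylinders that violate (A1) or (A2). For singular sets of higher dimension we prove only Corollary \ref{c:higher}. If $N$ is admissible and integrable but not rigid, then Theorem \ref{t:vol} shows that all nearby tangent cones are cylinders over cones with smooth cross-section. It does not show that they coincide.

\subsection{Normalizations}
We write $\Delta=\Tr\nabla^2$, and the sign of the curvature is fixed by $R_{ikjk}=\Ric_{ij}$. The volume of a metric space is its top-dimensional Hausdorff measure. Constants $C$ may change from line to line, but they never depend on the index of a sequence.

\section{The proof of uniqueness}

In this section we list four properties of a sequence of Einstein spaces converging to $S(N)$, and we deduce all of the theorems from them. Sections \ref{s:HK}--\ref{s:linear} prove the four properties.

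\subsection{Einstein spaces}\label{ss:spaces}
Fix $\epsilon_0>0$. The \emph{density} at a point is the limit, as $r\to0$, of the volume of the ball of radius $r$ divided by the volume of the Euclidean one. A compact metric space $Y$ is an \emph{Einstein space} if:
\begin{enumerate}
\item[(Y1)] $Y$ with its $(m+1)$-dimensional Hausdorff measure is an $\mathrm{RCD}(m,m+1)$ space.
\item[(Y2)] Near each point of density greater than $1-\epsilon_0$, the space $Y$ is a smooth Riemannian manifold with $\Ric=m\,g$.
\end{enumerate}
The points in (Y2) are called \emph{smooth}. They form an open set and have density one. The closeness required in Theorem \ref{t:vol} depends on $N$ and $\epsilon_0$.

Suppose that $\RR^l\times C(Y)$, $l\geq0$, is a noncollapsed limit of $(n+l)$-manifolds with $|\Ric|\to0$. Then $Y$ is an Einstein space with $\epsilon_0=\epsilon_0(n+l)$. Indeed, (Y1) follows from the splitting theorem \cite{G} and the cone theorem \cite{Ke1}. By the $\epsilon$-regularity theorem of \cite{An}, \cite{ChC2}, the limit is smooth and Ricci-flat near every point of density close to one, and this gives (Y2).

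\begin{Lem}\label{l:basic}
Einstein spaces have the following properties.
\begin{enumerate}
\item[(a)] Almost every point is smooth.
\item[(b)] If a minimizing segment starts at a smooth point, then all of its points, except possibly the last, are smooth.
\item[(c)] If $Y_i\to S(N)$, then there are $T_i\to\pi/2$ and open embeddings of $(-T_i,T_i)\times N$ into the smooth part of $Y_i$ so that the pulled back metrics converge to $\bar g$ in $C^\infty_{loc}$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \cite{DG}, the density of a space satisfying (Y1) is one almost everywhere, and the volumes of balls in such spaces are Gromov-Hausdorff continuous. The first fact gives (a).

For (b) we use the H\"older continuity theorem of Colding and Naber \cite{CN1}, proved for RCD spaces by Deng \cite{De}. It says that if $\alpha$ is a minimizing segment and $s,s'$ lie in a compact subinterval of its interior, then
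\begin{equation}
d_{GH}\big(B_r(\alpha(s)),B_r(\alpha(s'))\big)\leq C\,r\,|s-s'|^{\kappa}
\end{equation}
for some $\kappa>0$ and all small $r$. By the continuity of volume, the density is continuous along the interior of $\alpha$. It equals one near the starting point and takes no value in $(1-\epsilon_0,1)$. Hence it equals one on the whole interior.

For (c), small balls about a smooth point of $S(N)$ have almost Euclidean volume. The same then holds for the nearby balls in $Y_i$. By the Bishop-Gromov inequality and (Y2), a ball of definite size in $Y_i$ consists of smooth points. On it, \cite{An} bounds the harmonic radius from below, and the Einstein equation bounds all derivatives of the metric in harmonic coordinates. The usual patching of charts gives the embeddings.
\end{proof}

\subsection{The minimal equator and the four key properties}\label{ss:key}
Let $Y_i\to S(N)$ be Einstein spaces. The equator $\{t=0\}$ is totally geodesic in $S(N)$, and its Jacobi operator is $\Delta+m$. Since $N$ is not the unit sphere, this operator is invertible by the Lichnerowicz-Obata theorem. Thus Lemma \ref{l:basic}(c) and the implicit function theorem give, for large $i$, closed minimal hypersurfaces $\Sigma_i\subset Y_i$ that converge smoothly to the equator.

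Set $\Omega_T=[-T,T]\times N$. For each $T<\pi/2$, the normal exponential map of $\Sigma_i$ converges smoothly on $\Omega_T$ to that of the equator. It is therefore an embedding for large $i$. In these coordinates the metric of $Y_i$ is
\begin{equation}
g=dt^2+\gamma_t\,,\qquad \gamma_t\to\cos^2t\;g_0\ \text{ in }C^\infty(\Omega_T)\text{ as }i\to\infty\,.
\end{equation}
We often omit the index $i$. A path from $\Sigma_i$ that leaves $\Omega_T$ has length at least $T$, so $|t|$ is the distance to $\Sigma_i$ on $\Omega_T$. Define
\begin{equation}
\II=\Hess t\,,\qquad H=\Tr\II\,,\qquad B=\II-\frac{H}{m}\,\gamma_t\,,\qquad Z=\cos t\;B\,,
\end{equation}
and set $\delta_i=\|B_i\|_{L^2(\Omega_{\pi/4})}$. We will prove:
\begin{enumerate}
\item There is $c=c(m)>0$ so that, for each $T<\pi/2$ and all large $i$,
\begin{equation}
\Vol(Y_i)\leq I\,\Vol(\Sigma_i)-c\int_{\Omega_T}|Z_i|^2\,.
\end{equation}
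If $\Vol(Y_i)\geq I\,\Vol(\Sigma_i)$, then $Y_i$ is isometric to $S(\Sigma_i)$.
\item Given $T<T'<\pi/2$ and $k$, there is $C$ so that for all large $i$
\begin{align}
\|Z_i\|_{C^k(\Omega_T)}&\leq C\,\|B_i\|_{L^2(\Omega_{T'})}\,,\label{e:2a}\\
\|\cL Z_i-(m-1)Z_i\|_{C^k(\Omega_T)}+\|\dv Z_i\|_{C^k(\Omega_T)}&\leq C\,\|B_i\|^2_{L^2(\Omega_{T'})}\,.\label{e:2b}
\end{align}
Here $\cL$ and $\dv$ are those of $Y_i$.
\item If $N$ is integrable, then for all large $i$
\begin{equation}
|\Vol(\Sigma_i)-\Vol(N)|\leq C\,\delta_i^2\,.
\end{equation}
If $\delta_i=0$, then $\Sigma_i$ is Einstein, and it is isometric to $N$ when $N$ is rigid.
\item Let $N$ be admissible, and let $Z$ be a smooth symmetric $2$-tensor on the smooth part of $S(N)$ with
\begin{equation}\label{e:lin}
Z(\partial_t,\cdot)=0\,,\quad\Tr Z=0\,,\quad\dv Z=0\,,\quad\cL Z=(m-1)\,Z\,.
\end{equation}
If $Z\in L^2$, then $Z=0$.
\end{enumerate}
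It is essential that $c$ in (1) does not depend on $T$.

\subsection{Volume comparison}

\begin{proof}[Proof of Theorem \ref{t:vol} assuming (1)--(4)]
Let $Y_i\to S(N)$ be Einstein spaces with $\Vol(Y_i)\geq I\,\Vol(N)$. It suffices to show that, for large $i$, equality holds and $Y_i$ has the stated form.

By (1) and (3), there is $C_0$ so that, for each $T<\pi/2$ and all large $i$,
\begin{equation}\label{e:L2}
\int_{\Omega_T}|Z_i|^2\leq\frac{I}{c}\,\big(\Vol(\Sigma_i)-\Vol(N)\big)\leq C_0\,\delta_i^2\,.
\end{equation}
The constant $C_0$ does not depend on $T$.

Suppose that $\delta_i>0$ along a subsequence. By \eqref{e:L2}, we have $\|B_i\|_{L^2(\Omega_{T'})}\leq C(T')\,\delta_i$ for each $T'<\pi/2$. Hence \eqref{e:2a} gives a further subsequence along which $Z_i/\delta_i$ converges in $C^\infty_{loc}$ to a tensor $Z$. Since $\delta_i\to0$, it follows from \eqref{e:2b} that $Z$ satisfies \eqref{e:lin}. Passing to the limit in \eqref{e:L2} and then letting $T\to\pi/2$ gives $\int|Z|^2\leq C_0$. Thus $Z=0$ by (4). This is a contradiction, since $\|Z/\cos t\|_{L^2(\Omega_{\pi/4})}=1$.

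Therefore $\delta_i=0$ for large $i$. By (3), $\Sigma_i$ is Einstein, has the same volume as $N$, and is isometric to $N$ in the rigid case. The second claim in (1) now gives $Y_i=S(\Sigma_i)$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{t:eff}]
If the unit balls about the vertices of two cones are close, then so are the cross-sections. Thus Theorem \ref{t:vol} gives $\epsilon_1>0$ with the following property. If $Y$ is an Einstein space with $\Vol(Y)=\Vol(S(N))$ and the unit ball of $C(Y)$ is within $\epsilon_1$ of $B_1(v)$, then $Y$ is isometric to $S(N)$. We may assume that $\epsilon\leq\epsilon_1$.

Suppose that the theorem fails for a sequence $\sigma_i\to0$. Since $\Theta_r$ is continuous in $r$, the $i$-th counterexample has a radius $s_i\in[r_1,r_2]$ with $\Theta_{s_i}=\epsilon$. Rescale so that $s_i=1$ and pass to a subsequential limit. This is a noncollapsed limit of manifolds with $|\Ric|\to0$. By \eqref{e:pinch} and volume convergence, each ball about its base point has the same volume as the corresponding ball about $v$. By \cite{ChC1}, the limit is a cone $C(Y)$. Its cross-section is an Einstein space with $\Vol(Y)=\Vol(S(N))$, and its unit ball is at distance exactly $\epsilon$ from $B_1(v)$. This contradicts the choice of $\epsilon_1$.
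\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:local}]
Fix $\epsilon>0$. In Theorem \ref{t:main}, the Bishop-Gromov inequality and volume convergence show that the ratio in \eqref{e:pinch} tends to one as $r\to\infty$. Choose $r_1$ so large that \eqref{e:pinch} holds for all $r\geq\sigma\,r_1$, and so that $\Theta_{r_1}\leq\sigma$. Theorem \ref{t:eff} applies for every $r_2$, so $\Theta_r\leq\epsilon$ for all $r\geq r_1$.

In Theorem \ref{t:local}, the ratio tends to one as $r\to0$. Choose $r_2$ so small that the Ricci bound holds and \eqref{e:pinch} holds for all $r\leq r_2/\sigma$, and so that $\Theta_{r_2}\leq\sigma$. Then let $r_1\to0$.
\end{proof}

The same argument gives a conditional result for cylinders with a larger Euclidean factor. The case $m=3$ is in \cite{HO}.

\begin{Cor}\label{c:higher}
Let $N$ be rigid and admissible, and let $X$ be a noncollapsed limit of $(n+l)$-manifolds with bounded Ricci curvature. If every tangent cone at $x\in X$ splits off $\RR^l$ and one of them is $\RR^{l+1}\times C(N)$, then the tangent cone at $x$ is unique.
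\end{Cor}

\begin{proof}
Otherwise, continuity in the scale gives tangent cones $\RR^l\times C(Y_i)$ that converge to $\RR^{l+1}\times C(N)$ and are not isometric to it. Since $C(N)$ contains no line, the limit of the $\RR^l$ factors is a subspace of $\RR^{l+1}$, and hence $Y_i\to S(N)$. Since $\Vol(Y_i)=\Vol(S(N))$, this contradicts Theorem \ref{t:vol}.
\end{proof}

\section{The volume lost along normal geodesics}\label{s:HK}

In this section we prove property (1). Without the remainder term, the inequality is that of Heintze and Karcher \cite{HK}; see \cite{Ke2} for RCD spaces. Write $Y=Y_i$ and $\Sigma=\Sigma_i$.

For a unit normal $\xi$ to $\Sigma$, let $\ell(\xi)$ be the supremum of the times $t$ such that the geodesic in the direction $\xi$ stays in the smooth part on $[0,t]$ and realizes the distance to $\Sigma$. Let $\psi^m$ be the Jacobian of the normal exponential map along this geodesic, so that $\psi>0$ on $[0,\ell(\xi))$. By Lemma \ref{l:basic}(b), every smooth point of $Y$ is reached by one of these geodesics at a time $t\leq\ell(\xi)$. Hence Lemma \ref{l:basic}(a) and the area formula give
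\begin{equation}\label{e:area}
\Vol(Y)\leq\int\int_0^{\ell(\xi)}\psi^m\,dt\,d\xi\,.
\end{equation}
The outer integral is over the unit normal bundle, which has total measure $2\Vol(\Sigma)$.

Fix $\xi$. The quantities $H$ and $B$ are defined along the geodesic on all of $[0,\ell(\xi))$. We have $\psi'/\psi=H/m$, and the traced Riccati equation is
\begin{equation}\label{e:ricc}
H'+\frac{H^2}{m}+|B|^2+m=0\,.
\end{equation}
It follows that $\psi''+\psi=-\frac1m\,|B|^2\,\psi$. Since $\Sigma$ is minimal, $\psi(0)=1$ and $\psi'(0)=0$. Therefore
\begin{equation}\label{e:duh}
\psi(t)=\cos t-\frac1m\int_0^t\sin(t-s)\,|B|^2(s)\,\psi(s)\,ds\,.
\end{equation}
In particular, $\ell(\xi)\leq\pi/2$ and $\psi\leq\cos t$.

\begin{proof}[Proof of the inequality in (1)]
Given $T$, set $T'=\frac12\left(T+\frac\pi2\right)$. For large $i$ we have $\ell(\xi)>T'$ for every $\xi$. Using $\cos^mt-\psi^m\geq\cos^{m-1}t\,(\cos t-\psi)$ and then \eqref{e:duh}, we get
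\begin{equation}\label{e:loss}
\frac I2-\int_0^{\ell(\xi)}\psi^m\,dt\geq\frac1m\int_0^T|B|^2(s)\,\psi(s)\int_s^{T'}\cos^{m-1}t\,\sin(t-s)\,dt\,ds\,.
\end{equation}
Fix $s\in[0,T]$ and put $\rho=\frac\pi2-s$. The interval $[s+\frac\rho4,\,s+\frac\rho2]$ lies in $[s,T']$. On it we have $\cos t\geq\rho/\pi$ and $\sin(t-s)\geq\rho/(2\pi)$. So the inner integral in \eqref{e:loss} is at least
\begin{equation}
c(m)\,\rho^{m+1}\geq c(m)\,\cos^{m+1}s\geq c(m)\,\cos^2s\;\psi^{m-1}(s)\,.
\end{equation}
Thus the right side of \eqref{e:loss} is at least $c\int_0^T|Z|^2\,\psi^m\,ds$, with $c$ depending only on $m$. Integrating over $\xi$ and using \eqref{e:area} gives the claim.
\end{proof}

\begin{proof}[Proof of the second claim in (1)]
Suppose that $\Vol(Y)\geq I\,\Vol(\Sigma)$. By \eqref{e:area} and \eqref{e:duh}, almost every $\xi$ has $\ell(\xi)=\pi/2$ and $\psi=\cos t$. Taking limits of these segments and using Lemma \ref{l:basic}(b), we see that the same holds for every $\xi$. Hence $B=0$, $H=-m\tan t$, and $\gamma_t=\cos^2t\;\gamma_0$.

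The normal exponential map is therefore a local isometry on the smooth part of $S(\Sigma)$. It is injective there because each normal geodesic minimizes up to time $\pi/2$. It extends to a $1$-Lipschitz map $\Psi:S(\Sigma)\to Y$. The image is compact and has full measure, so $\Psi$ is onto.

The two poles are mapped to points at distance $\pi/2$ from $\Sigma$. Suppose that they had the same image $z$. Then $z$ would locally disconnect $Y$, so it would not be smooth. But a minimizing segment between nearby points on opposite sides would pass through $z$, contradicting Lemma \ref{l:basic}(b). Thus $\Psi$ is a homeomorphism of length spaces that is a local isometry away from two points. It is therefore an isometry.
\end{proof}

\section{Estimates for the trace-free second fundamental form}\label{s:est}

In this section we prove property (2). Because $\Sigma$ is minimal, the mean curvature of the parallel hypersurfaces agrees with that of the model up to an error quadratic in $B$. This lets us pass from $Z$ to a Hessian, which satisfies an elliptic equation.

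Set $u=\sin t$ and $\eta=H+m\tan t$, and define
\begin{equation}\label{e:K}
K=\Hess u+u\,g=\cos t\;\II+\sin t\;\gamma_t=Z+\frac{\tau}{m}\,\gamma_t\,,
\end{equation}
where $\tau=\Tr K=\eta\,\cos t$.

\begin{Lem}\label{l:K}
We have
\begin{equation}\label{e:Keq}
\dv K=d\tau\,,\qquad\cL K-(m-1)\,K=\Hess\tau+\tau\,g\,.
\end{equation}
\end{Lem}

\begin{proof}
Since $\Ric=m\,g$, the Ricci identities give
\begin{align}
\dv\Hess u&=d\Delta u+m\,du\,,\\
\cL\Hess u&=\Hess\Delta u+2m\,\Hess u\,.
\end{align}
We also have $\dv(u\,g)=du$ and $\cL(u\,g)=(\Delta u+2m\,u)\,g$. Add these identities and substitute $\Delta u=\tau-(m+1)\,u$.
\end{proof}

\begin{Lem}\label{l:tau}
Given $T<\pi/2$ and $k$, there is $C$ so that $\|\tau\|_{C^k(\Omega_T)}\leq C\,\|B\|^2_{C^k(\Omega_T)}$ for all large $i$.
\end{Lem}

\begin{proof}
By \eqref{e:ricc} and the minimality of $\Sigma$,
\begin{equation}\label{e:eta}
\eta'+\left(\frac Hm-\tan t\right)\eta=-|B|^2\,,\qquad\eta|_{t=0}=0\,.
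\end{equation}
All derivatives of the coefficient are bounded on $\Omega_T$, uniformly in $i$. Solve this linear equation with an integrating factor and differentiate the resulting formula.
\end{proof}

\begin{proof}[Proof of (2)]
Put $\beta=\|B\|_{L^2(\Omega_{T'})}$. Since the metrics converge smoothly, $\beta\to0$ and every $C^J(\Omega_{T'})$ norm of $B$ is bounded. For $J$ large, the Gagliardo-Nirenberg interpolation inequality gives
\begin{equation}
\|B\|_{C^{k+3}(\Omega_{T'})}\leq C\,\beta^{3/4}\,\|B\|^{1/4}_{C^J(\Omega_{T'})}\leq C\,\beta^{3/4}\,.
\end{equation}
By Lemma \ref{l:tau}, $\|\tau\|_{C^{k+3}(\Omega_{T'})}\leq C\,\beta^{3/2}$. Interior elliptic estimates for the second equation in \eqref{e:Keq} now give
\begin{equation}\label{e:Kest}
\|K\|_{C^k(\Omega_T)}\leq C\left(\|K\|_{L^2(\Omega_{T'})}+\|\tau\|_{C^{k+3}(\Omega_{T'})}\right)\leq C\,\beta\,.
\end{equation}
Together with \eqref{e:K}, this proves \eqref{e:2a} for every $k$.

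Using \eqref{e:2a} in Lemma \ref{l:tau} improves the bound on $\tau$ to $\|\tau\|_{C^{k+2}(\Omega_T)}\leq C\,\beta^2$. Then \eqref{e:K} and \eqref{e:Keq} give \eqref{e:2b}.
\end{proof}

\section{The volume of the equator}\label{s:equator}

In this section we prove property (3). For a metric $\gamma$ on $N$ with scalar curvature $R_\gamma$, set
\begin{equation}
E(\gamma)=\Ric_\gamma-(m-1)\,\gamma\,,\qquad\cS(\gamma)=\int_N\big(R_\gamma-(m-1)(m-2)\big)\,d\mu_\gamma\,.
\end{equation}
Metrics with $E=0$ are critical points of $\cS$, and $\cS(g_0)=2(m-1)\Vol(N)$.

Let $\mathcal K$ be the space of trace-free, divergence-free solutions of $\cL h=0$ on $(N,g_0)$, and let $\Pi$ be the $L^2$ projection onto it. We say that $N$ is \emph{integrable} if there is a smooth finite dimensional manifold of metrics $g_1$ through $g_0$, with tangent space $\mathcal K$ at $g_0$, such that $E(g_1)=0$ and $\dv_{g_0}g_1=0$. If $N$ is rigid, then this holds with the manifold $\{g_0\}$.

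\begin{Lem}\label{l:EH}
Let $N$ be integrable. If $\gamma$ is sufficiently close to $g_0$ in $C^\infty$, then
\begin{equation}
|\cS(\gamma)-\cS(g_0)|\leq C\,\|E(\gamma)\|^2_{C^1(\gamma)}\,.
\end{equation}
If $N$ is rigid and $E(\gamma)=0$, then $\gamma$ is isometric to $g_0$.
\end{Lem}

\begin{proof}
Both sides are invariant under diffeomorphisms. By the slice theorem \cite{E}, we may assume that $\gamma-g_0$ is divergence-free and small in $C^{2,\alpha}$. On divergence-free tensors, the linearization of $E$ at $g_0$ is (see \cite{Be})
\begin{equation}
E'(h)=-\tfrac12\,\cL h-\tfrac12\,\Hess\Tr h\,,\qquad\Tr E'(h)=-(\Delta+m-1)\Tr h\,.
\end{equation}
The operator $\Delta+m-1$ is invertible by the Lichnerowicz bound. So the second equation estimates $\Tr h$, and the first is then an elliptic equation for $h$. In particular, the kernel of $E'$ on divergence-free tensors is $\mathcal K$, and
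\begin{equation}\label{e:inj}
\|h\|_{C^{2,\alpha}}\leq C\,\|E'(h)\|_{C^\alpha}\quad\text{if }\dv h=0\text{ and }\Pi h=0\,.
\end{equation}

By integrability and the inverse function theorem, there is an Einstein metric $g_1$ in the given family, close to $g_0$, such that $h=\gamma-g_1$ has $\Pi h=0$. We have
\begin{equation}
\|E(\gamma)-E'(h)\|_{C^\alpha}=\|E(\gamma)-E(g_1)-E'(h)\|_{C^\alpha}\leq o(1)\,\|h\|_{C^{2,\alpha}}
\end{equation}
as $\gamma\to g_0$. Hence \eqref{e:inj} gives $\|h\|_{C^{2,\alpha}}\leq C\,\|E(\gamma)\|_{C^\alpha}$.

The metric $g_1$ is joined to $g_0$ by a smooth path of critical points, so $\cS(g_1)=\cS(g_0)$. Taylor's formula at the critical point $g_1$ gives $|\cS(\gamma)-\cS(g_1)|\leq C\,\|h\|^2_{C^{2,\alpha}}$, which proves the first claim. If $N$ is rigid, then $g_1=g_0$, and $E(\gamma)=0$ forces $h=0$.
\end{proof}

\begin{proof}[Proof of (3)]
Let $\gamma_0$ be the metric of $\Sigma$, and let $R_t=R(\cdot,\partial_t,\cdot,\partial_t)$. Since $H=0$ on $\Sigma$, the Gauss and Riccati equations there are
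\begin{equation}
\Ric_{\gamma_0}=m\,\gamma_0-R_t-\II^2\,,\qquad\nabla_{\partial_t}\II+\II^2+R_t=0\,.
\end{equation}
Differentiating \eqref{e:K} gives $\nabla_{\partial_t}K=\nabla_{\partial_t}\II+\gamma_0$ on $\Sigma$. Therefore
\begin{equation}\label{e:gauss}
E(\gamma_0)=\nabla_{\partial_t}K\,,\qquad R_{\gamma_0}=m(m-1)-|B|^2\,.
\end{equation}
The second identity is the trace of the first, combined with \eqref{e:eta}.

Apply \eqref{e:2a} and \eqref{e:Kest} with $T=\pi/8$ and $T'=\pi/4$. This gives $|B|\leq C\,\delta_i$ on $\Sigma$ and $\|E(\gamma_0)\|_{C^1}\leq C\,\delta_i$. Integrating the second identity in \eqref{e:gauss}, we find
\begin{equation}
2(m-1)\big(\Vol(\Sigma)-\Vol(N)\big)=\cS(\gamma_0)-\cS(g_0)+\int_\Sigma|B|^2\,.
\end{equation}
The right side is $O(\delta_i^2)$ by Lemma \ref{l:EH}. If $\delta_i=0$, then $E(\gamma_0)=0$, and the last claim of (3) also follows from Lemma \ref{l:EH}.
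\end{proof}

\section{The linearized equation}\label{s:linear}

It remains to prove property (4). This is the only place where admissibility is used. We separate variables; see Kr\"oncke \cite{Kr} for the spectral theory of suspensions.

\begin{Lem}\label{l:sep}
Let $Z=\cos^2t\;h_t$ satisfy \eqref{e:lin}. Then each $h_t$ is trace-free and divergence-free on $(N,g_0)$, and
\begin{equation}\label{e:sep}
h_t''-m\tan t\;h_t'+\frac{1}{\cos^2t}\,\cL_{g_0}h_t=(m-1)\,h_t\,.
\end{equation}
\end{Lem}

\begin{proof}
Put $f=\cos t$. For $U,V,W$ tangent to $N$, we have $\nabla_{\partial_t}Z=f^2\,h_t'$ and
\begin{equation}
(\nabla_UZ)(V,W)=f^2\,(\nabla^{g_0}_Uh_t)(V,W)\,,\qquad(\nabla_UZ)(\partial_t,W)=-\frac{f'}{f}\,Z(U,W)\,.
\end{equation}
Hence the tangential part of $\dv Z$ is $\dv_{g_0}h_t$, which gives the first claim. The tangential part of $\Delta Z$ is
\begin{equation}
f^2\left(h_t''+m\,\frac{f'}{f}\,h_t'\right)+\Delta_{g_0}h_t-2\,(f')^2\,h_t\,.
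\end{equation}
By the Gauss equation and $\Tr h_t=0$, the tangential part of $R_{ikj\ell}Z_{k\ell}$ is $R^{g_0}_{ikj\ell}(h_t)_{k\ell}+(f')^2\,(h_t)_{ij}$. The terms containing $(f')^2$ cancel in $\cL Z$, and \eqref{e:sep} follows.
\end{proof}

\begin{proof}[Proof of (4)]
The trace-free, divergence-free tensors on $N$ have an orthonormal basis of eigentensors of $\cL_{g_0}$. Let $h$ be one of these, with eigenvalue $\mu$, and set $\phi(t)=\int_N\langle h_t,h\rangle$. It suffices to show that $\phi=0$. By Lemma \ref{l:sep} and the $L^2$ bound,
\begin{equation}\label{e:ode}
\phi''-m\tan t\;\phi'-\frac{\mu}{\cos^2t}\,\phi=(m-1)\,\phi\,,\qquad\int_{-\pi/2}^{\pi/2}\phi^2\cos^mt\,dt<\infty\,.
\end{equation}
Define
\begin{equation}
\nu=\sqrt{\tfrac14(m-1)^2+\mu}\,,\qquad a=\tfrac12(m-1)-\nu\,.
\end{equation}
Then $\mu=-a\,(m-1-a)$. Condition (A1) says exactly that $\nu\geq1$, or equivalently that $a\leq\frac{m-3}{2}$.

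Write $\phi(t)=(\cos t)^{-a}\,p(x)$ with $x=\sin t$. Then \eqref{e:ode} becomes
\begin{gather}
(1-x^2)\,p''-(2\nu+2)\,x\,p'+(a-1)(m-1-a)\,p=0\,,\label{e:geg}\\
\int_{-1}^1p^2\,(1-x^2)^\nu\,dx<\infty\,.\label{e:weight}
\end{gather}
The points $x=\pm1$ are regular singular points of \eqref{e:geg}, with exponents $0$ and $-\nu$. So, at each endpoint, $p$ is either analytic or asymptotic to a nonzero multiple of $(1-x^2)^{-\nu}$. Since $\nu\geq1$, the second possibility violates \eqref{e:weight}. Thus $p$ is smooth on $[-1,1]$.

The operator $(1-x^2)\,\partial_x^2-(2\nu+2)\,x\,\partial_x$ is symmetric on $C^\infty([-1,1])$ for the weight $(1-x^2)^\nu$. The Gegenbauer polynomials form a complete orthogonal system of eigenfunctions, with eigenvalues $-q\,(q+2\nu+1)$ for $q=0,1,2,\dots$. If $p\neq0$, it follows that
\begin{equation}
(a-1)(m-1-a)=q\,(q+m-2a)
\end{equation}
for some integer $q\geq0$. As an equation for $q$, this has the roots $a-1$ and $a+1-m$, and the second is negative. Hence $a=q+1$ is an integer with $1\leq a\leq\frac{m-3}{2}$. This contradicts (A2), so $p=0$.
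\end{proof}

\appendix

\section{Examples of admissible cross-sections}\label{s:ex}

A strictly stable Einstein manifold is one whose eigenvalues are all positive, so it is rigid and admissible. On a spherical space form, $\cL h=\Delta h-2\,h$ for trace-free $h$. Hence space forms are strictly stable.

\begin{Pro}
Let $m\geq11$.
\begin{enumerate}
\item[(a)] If $N$ has nonnegative sectional curvature and none of $0$, $-(m-2)$, $-2(m-3)$ is an eigenvalue, then $N$ is rigid and admissible.
\item[(b)] The Einstein product $\Sp^p\times\Sp^q$, with $p,q\geq2$ and $p+q=m$, is rigid and admissible.
\end{enumerate}
\end{Pro}

\begin{proof}
For (a), diagonalize $h$ at a point, with eigenvalues $h_i$. Since $R_{ijij}\geq0$,
\begin{equation}
\sum_{i,j}R_{ijij}\,h_i\,h_j\leq\sum_{i,j}R_{ijij}\,h_i^2=(m-1)\,|h|^2\,.
\end{equation}
Thus every eigenvalue satisfies $\mu\geq-2(m-1)$. For $m\geq11$ we have $8(m-1)\leq(m+1)(m-3)$, which gives (A1). If $3\leq j\leq\frac{m-3}{2}$, then
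\begin{equation}
j\,(m-1-j)\geq3\,(m-4)>2\,(m-1)\,.
\end{equation}
So (A2) needs to be checked only for $j=1$ and $j=2$, where it holds by assumption.

For (b), let $g_1$ and $g_2$ be the metrics of the factors. Decompose a symmetric $2$-tensor as
\begin{equation}
h=f_1\,g_1+f_2\,g_2+h_1+h_2+h_{12}\,,
\end{equation}
where $h_1$ and $h_2$ are trace-free and tangent to the respective factors, and $h_{12}$ is the mixed part. The operator $\cL$ preserves this decomposition. On $h_1$ and $h_2$ it is $\Delta$ minus a positive constant. On $h_{12}$ it is $\Delta$, and there are no nonzero parallel mixed tensors.

Hence an eigentensor with $\mu\leq0$ has the form $f_1\,g_1+f_2\,g_2$. It is divergence-free only if $f_1$ is constant along the first factor and $f_2$ is constant along the second. It is trace-free only if $p\,f_1+q\,f_2=0$. So $f_1$ and $f_2$ are constant, and $\mu=-2(m-1)$. This is none of the three numbers in (a), and (b) follows.
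\end{proof}

\end{document}
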